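\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\NN}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\KK}{\mathcal K}
\newcommand{\YY}{\mathcal Y}
\newcommand{\h}{\mathbf h}
\newcommand{\ii}{\mathbf i}
\newcommand{\bD}{\mathbf D}
\newcommand{\cf}{\mathfrak c}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\lx}{\lesssim_X}
\newcommand{\lp}{\lessapprox}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Wave maps at and above the two-bubble threshold]{Wave maps into surfaces at and above twice the ground state energy}
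\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lawrie and Oh proved that a smooth degree zero wave map from $\R^{1+2}$ into a closed oriented surface is globally regular and scatters if its energy is less than twice that of the ground state. We continue this theorem across the threshold, with no symmetry assumption on the map or the target. For data in a compact set of smooth maps, with energy exceeding the threshold by at most a small $\eps$, the solution scatters in at least one time direction. In the other it stays smooth for a time at least $c|\log\eps|^{3/2}$, and for all time if $\eps=0$. If it does not scatter, then during this time it forms two separated bubbles whose scales satisfy $\log(1/\la)\approx t^{2/3}$. For the round sphere we construct a smooth non-scattering solution with exactly the threshold energy.
\end{abstract}

\maketitle

\section{Introduction}

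We study the energy critical wave map equation for maps
\[
\Phi:\R^{1+2}\to(\NN,\h),
\]
where $(\NN,\h)$ is a closed oriented surface. By the threshold theorem of Sterbenz and Tataru \cite{ST1,ST2}, a solution is globally regular and scatters if it has less energy than every nonconstant harmonic sphere. Such spheres exist only in genus zero, so we assume throughout that $\NN$ has genus zero. One of least energy is called a ground state. Lawrie and Oh \cite{LO} showed that the threshold doubles for maps of degree zero. Our purpose is to describe what happens when this second threshold is reached and crossed.

\begin{thm}[Main results, simple version]
Fix a compact set of smooth degree zero data. If the energy exceeds twice that of the ground state by at most a small $\eps\ge0$, then the wave map scatters in at least one time direction and is smooth for $|t|<c|\log\eps|^{3/2}$. For $\eps=0$ it is globally regular. When $\NN$ is the round sphere, scattering in the other direction fails for some smooth data with $\eps=0$.
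\end{thm}

We now fix the setting. By uniformization we take $\NN=\Sp^2\subset\R^3$, with $\h$ equal to a smooth positive function $\cf$ times the round metric. Let $A$ be the area of $\NN$. The equation has the form
\[
\p_t^2\Phi-\Delta\Phi=\Gamma(\Phi)(\p^\alpha\Phi,\p_\alpha\Phi),\qquad (\Phi,\p_t\Phi)(0)=(\Phi_0,\Phi_1),
\]
with $\Gamma$ smooth. A smooth finite energy solution has a maximal interval of existence $(T_-,T_+)$. It conserves the energy and the degree,
\[
\E=\frac12\int_{\R^2}|\p_t\Phi|_\h^2+|\na\Phi|_\h^2\,dx,\qquad \deg\Phi=\frac1A\int_{\R^2}\Phi^*\omega,
\]
where $\omega$ is the area form. Finite energy harmonic maps are holomorphic or antiholomorphic in $z=x_1+ix_2$, and the nonconstant ones have nonzero degree; see \cite[Section 2]{LO}. The ground states have energy $A$ and degree $\pm1$. They are the maps
\[
O\,Q\Big(\frac{z-\xi}{\la}\Big),\qquad Q(z)=\frac{(2\Re z,\,2\Im z,\,|z|^2-1)}{1+|z|^2},
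\]
with $O\in O(3)$, center $\xi\in\C$ and scale $\la>0$.

As in \cite{LO}, we say that $\Phi$ \emph{scatters forward} if $T_+=\infty$ and the $S$-norm of \cite{ST1} is finite on $[0,\infty)$, and similarly backward. Our starting point is the following theorem.

\begin{thm}[Sterbenz--Tataru {\cite[Theorems 1.3 and 1.5]{ST2}}, see {\cite[Theorem 1.2]{LO}}]\label{t:st}
If a smooth finite energy wave map does not scatter forward, then there are $t_n\to T_+$, $x_n$ and $r_n$ such that $\Phi(t_n+r_nt,x_n+r_nx)$ converges in $H^1_{\rm loc}((-1,1)\times\R^2)$ to a Lorentz transform of a nonconstant finite energy harmonic map.
\end{thm}

The theorem of Lawrie and Oh \cite[Theorem 1.4]{LO} states that smooth degree zero data with $\E<2A$ scatter in both directions. The constant cannot be increased: degree zero blow-up occurs at energies arbitrarily close to $2A$, by \cite[Section 3.1]{CKLS} for the round sphere and by Colbrook \cite[Corollary 1.4]{Col} for every metric.

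The threshold itself has been studied for equivariant maps into the round sphere. Jendrej and Lawrie \cite{JL} treated the classes $k\ge2$, where the corresponding energy is $8\pi k$. Rodriguez \cite{Rod} treated the corotational class, where it is $2A=8\pi$. He proved scattering in one time direction, and constructed a solution in the energy class which blows up in finite time.

In our main theorem, compactness refers to the norm $\|\Phi_0\|_{L^\infty}+\|\na\Phi_0\|_{H^3}+\|\Phi_1\|_{H^3}$.

\begin{thm}[Main theorem]\label{t:main}
Let $\KK$ be a compact set of smooth degree zero data. There are $c,C>0$ with the following property. Let $0\le\eps\le c$, and put $T_\eps=c|\log\eps|^{3/2}$, with $T_0=\infty$. If $\Phi$ has data in $\KK$ and $\E\le2A+\eps$, then:
\begin{enumerate}
\item $\Phi$ scatters in at least one time direction.
\item $\Phi$ is smooth on $(-T_\eps,T_\eps)\times\R^2$.
\item If $\Phi$ does not scatter forward, then for $C\le t<T_\eps$ there are ground states $Q_\pm(t)$ of degree $\pm1$, with centers $\xi_\pm(t)$ and scales $\la_\pm(t)$, such that
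\begin{gather*}
\|\p_t\Phi\|_{L^2}+\|\na(\Phi-Q_+-Q_-)\|_{L^2}\le Ce^{-ct^{2/3}},\\
ct^{2/3}\le\log\frac1{\la_\pm}\le Ct^{2/3},\qquad c\le|\xi_+-\xi_-|\le C.
\end{gather*}
\end{enumerate}
For $\eps=0$, statements {\rm(1)} and {\rm(2)} hold for all smooth finite energy data of degree zero.
\end{thm}

\begin{thm}[Failure of scattering at the threshold]\label{t:ex}
Let $\NN$ be the round unit sphere. There is a smooth degree zero wave map on $\R^{1+2}$ with $\E=8\pi$ and $\na\Phi_0,\Phi_1\in\bigcap_kH^k$ which does not scatter forward.
\end{thm}

Thus the strict inequality in \cite{LO} can be dropped for global regularity, but not for scattering. Theorem~\ref{t:main} also shows that the blow-up solution of \cite{Rod} is not smooth.

Here is the heuristic behind the exponents. Two bubbles at unit distance, of scales $\la\le\mu$, have interaction energy of order $\la\mu$. The inertia of each scale is logarithmically large. If $\la\approx\mu$, this suggests $|\log\la|\,\ddot\la\approx\la$, hence $|\log\la|\approx t^{2/3}$. The excess energy is not felt until $\la^2\approx\eps$, which takes time $|\log\eps|^{3/2}$. If instead $\mu$ stays fixed, the small bubble can collapse in finite time. But it must then be fed by a singular incoming wave, which smooth data do not contain.

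\begin{rem}
We do not prove that the lifespan in (2) is optimal, although Theorem~\ref{t:ex} shows that the rate in (3), from which it is derived, is attained. We prove Theorem~\ref{t:ex} only for the round metric, and we do not address uniqueness of that solution.
\end{rem}

\begin{rem}
The combination of a modulation analysis with a virial no-return argument follows Duyckaerts--Merle \cite{DM} and \cite{JL,Rod}. Its use above a threshold goes back to Nakanishi--Schlag \cite{NS}. A different obstruction to blow-up coming from smoothness was found by Jendrej, Yin and Zhao \cite{JYZ} for $k$-equivariant maps with $k\ge2$. The rate $t^{2/3}$ appears in the multi-bubble solutions of Gu, Jendrej and Zhao \cite{GJZ} for the critical wave equation in four dimensions. The construction in Section~\ref{s:ex} uses the compactness scheme of Merle and Martel \cite{Mer,Mar}. It also uses the Bogomol'nyi factorization and the repulsivity of the conjugate operator, which were exploited for equivariant maps in \cite{RS,RR}.
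\end{rem}

\section{Proof of the main theorem}\label{s:main}

In this section $\Phi$ is a smooth degree zero wave map with $\E\le2A+\eps$, where $0\le\eps\le A$. Implicit constants depend only on $(\NN,\h)$ unless indicated. We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, and $\p$ for the space-time gradient.

\subsection{The distance to a two-bubble}
Let $\ii$ be the rotation by $\pi/2$ in $T\NN$. Let $e$ be the energy density, and put
\begin{gather*}
K=\tfrac12\int|\p_t\Phi|_\h^2,\qquad e_\pm=\tfrac14|\p_1\Phi\mp\ii\p_2\Phi|_\h^2,\qquad J=e_+-e_-,\\
\sigma_\pm=e\pm J=\tfrac12|\p_t\Phi|_\h^2+2e_\pm,\qquad p=2\h(\p_t\Phi,\p_z\Phi),\qquad H=\h(\p_z\Phi,\p_z\Phi).
\end{gather*}
Here $\h$ is extended complex bilinearly, as is the dot product below. We have $J\,dx=\Phi^*\omega$ and $|H|^2=e_+e_-$. Local conservation of energy and momentum reads
\begin{equation}\label{cons}
\p_te=2\Re\p_{\bar z}p,\qquad \p_tp=\p_z|\p_t\Phi|_\h^2+4\p_{\bar z}H.
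\end{equation}
Since $\p_tJ=\p_1\omega(\p_t\Phi,\p_2\Phi)+\p_2\omega(\p_1\Phi,\p_t\Phi)$, we also have
\begin{equation}\label{flux}
\p_t\sigma_\pm=\operatorname{div}F_\pm,\qquad |F_\pm|=2|\p_t\Phi|_\h\,e_\pm^{1/2}\le\sigma_\pm.
\end{equation}

A \emph{disc} means a round disc $\Omega$ in the Riemann sphere. Let $[\Phi]_\Omega^2$ be the Dirichlet integral of the harmonic extension of $\Phi|_{\p\Omega}$ to either side of $\p\Omega$. Define
\[
a(\Omega)=A-\int_\Omega J,\qquad m=\inf_\Omega\big(|a(\Omega)|+[\Phi]_\Omega^2\big).
\]
The quantity $m$ is M\"obius invariant, and it is continuous in time and in the data. Since $\int e_+=\int e_-$,
\begin{equation}\label{bog}
\tfrac12K+\int_\Omega e_-+\int_{\Omega^c}e_+=a(\Omega)+\tfrac12(\E-2A)\le a(\Omega)+\tfrac\eps2.
\end{equation}
In particular,
\begin{equation}\label{KH}
K+\Big(\int|H|\Big)^2\ls m+\eps.
\end{equation}
The following is a form of the key lemma of \cite{LO}.

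\begin{lem}\label{l:bub}
Suppose that a sequence of such wave maps converges in $H^1_{\rm loc}(I\times\R^2)$ to a Lorentz transform of a nonconstant finite energy harmonic map. Then $\inf_Im\to0$ along a subsequence. In particular, if $\Phi$ does not scatter forward, then $\liminf_{t\to T_+}m(t)=0$.
\end{lem}

\begin{proof}
A subsequence converges in $H^1_{\rm loc}(\R^2)$ on some time slice. Let $k\ne0$ be the degree of the limit. Take $\Omega=B_r$ if $k>0$, and its complement otherwise. Letting $n\to\infty$ and then $r\to\infty$ gives $[\Phi]_\Omega\to0$ and $a(\Omega)\to(1-|k|)A$. By \eqref{bog}, $a(\Omega)\ge-A/2$, so $|k|=1$. The last claim follows from Theorem~\ref{t:st}.
\end{proof}

We use the rigidity theorem of Bernand-Mantel, Muratov and Simon \cite[Theorem 2.4]{BMS}; see also \cite{Top}. It says that for every finite energy map $v:\R^2\to\Sp^2$ of degree $\pm1$ there is a ground state $Q'$ of the same degree with
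\[
\|\na(v-Q')\|^2\ls\|\na v\|^2-8\pi.
\]
For a pair of ground states $Q_\pm$ we put
\[
\la=\min\la_\pm,\quad\mu=\max\la_\pm,\quad D^2=\la^2+\mu^2+|\xi_+-\xi_-|^2,\quad\nu=\frac{\la\mu}{D^2},\quad R=\frac\la{\sqrt\nu}.
\]
Thus $D$ is the size of the configuration, and $R=D\sqrt{\la/\mu}$ is the radius of the neck around the smaller bubble.

\begin{lem}\label{l:static}
There is $\eta_0>0$ such that, whenever $\eps\le m\le\eta_0$, we have $m>0$ and there are ground states $Q_\pm$ of degree $\pm1$ with
\begin{gather}
\|\p_t\Phi\|^2+\|\na(\Phi-Q_+-Q_-)\|^2\ls m\approx\nu,\label{dec}\\
m+\int_S\sigma_\pm\approx m+\int_S|\na Q_\pm|^2\quad\text{for every measurable }S.\label{sig}
\end{gather}
\end{lem}

\begin{proof}
The harmonic extension of $\Phi|_{\p\Omega}$ stays within $O([\Phi]_\Omega)$ of $\Sp^2$. By conformal invariance it suffices to check this at the center of the unit disc, where it is Poincar\'e's inequality on the circle. If $[\Phi]_\Omega$ is small, radial projection therefore extends $\Phi|_\Omega$ to a sphere-valued map $v$ with energy $O([\Phi]_\Omega^2)$ on $\Omega^c$. Hence
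\begin{equation}\label{fill}
\int_\Omega J=A\deg v+O([\Phi]_\Omega^2).
\end{equation}

Let $m'>m$ be small, and choose $\Omega$ with $|a(\Omega)|+[\Phi]_\Omega^2\le m'$. Then $\deg v=1$, and \eqref{bog} gives $\|\na v\|^2-8\pi\ls m'$. Rigidity provides $Q_+$, and the same argument on $\Omega^c$ provides $Q_-$, with
\[
\|\na Q_+-1_\Omega\na\Phi\|^2+\|\na Q_--1_{\Omega^c}\na\Phi\|^2\ls m'.
\]
With \eqref{bog}, this proves \eqref{sig} and the first bound in \eqref{dec}, with $m'$ for $m$.

It also gives $\int\min_\pm|\na Q_\pm|^2\ls m'$. This integral is M\"obius invariant. So is $\nu$, because $1/\nu$ is twice the hyperbolic cosine of the distance between the points $(\xi_\pm,\la_\pm)$ of hyperbolic space. We may thus assume that $\xi_\pm=0$ and $\la_+=1/\la_-\le1$. Both quantities are then comparable to $\la_+^2$, so $\nu\ls m'$.

If $m=0$, let $m'\to0$ in the original coordinates. Then $\nu\to0$, so one of $\na Q_\pm$ tends weakly to zero along a subsequence. Its inner product with $\na\Phi$ tends to $8\pi$, a contradiction. So $m>0$, and we take $m'=2m$.

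Finally, in the normalized coordinates and for a large constant $n$, the energy on $\{1/n<|z|<1\}$ is $O(m+n^2\nu)$. Some $r\in(1/n,1)$ therefore has $[\Phi]_{B_r}^2\ls m/\log n+n^2\nu$. The energy on the symmetric difference of $B_r$ and $\Omega$ is $O(n^2m)$. So $a(B_r)$ is small, and \eqref{fill} gives $|a(B_r)|\ls[\Phi]_{B_r}^2$. Thus $m\ls m/\log n+n^2\nu$, and $m\ls\nu$.
\end{proof}

We say that $\Phi$ is \emph{$\eta$-close} at a given time if $m\le\eta$ and $\eps\le\eta m$. At each time when Lemma~\ref{l:static} applies we fix any choice of $Q_\pm$. Put $L=\log(1/m)$. For a label $j\in\{+,-\}$, let $j'$ be the other one. Define $\alpha_j,\beta_j\in\C^3$ and $\kappa_j\in\C$ by
\[
\p_zQ_j=\frac{\alpha_j}{(z-\xi_j)^2}+O\Big(\frac{\la_j^2}{|z-\xi_j|^3}\Big),\qquad\beta_j=\p_zQ_{j'}(\xi_j),\qquad\kappa_j=-\frac{\alpha_j\cdot\beta_j}{|\alpha_j||\beta_j|}.
\]
Then $\alpha_j\cdot\alpha_j=\beta_j\cdot\beta_j=0$ and $|\alpha_j|=\sqrt2\la_j$. If $\la_j\le L^2\la$, then $\la_j\ls L\sqrt mD$, and the formula for $Q$ gives
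\begin{equation}\label{other}
\begin{gathered}
|\alpha_j||\beta_j|=2\nu\,(1+O(\sqrt m)),\\
|\na Q_{j'}|+D|\na^2Q_{j'}|\ls|\beta_j|\approx m/\la_j\quad\text{on }B(\xi_j,D/2).
\end{gathered}
\end{equation}
If $\mu\le2L^2\la$, then
\begin{equation}\label{far}
\beta_j=\alpha_{j'}(\xi_+-\xi_-)^{-2}+O(m^{1/4}|\beta_j|),
\end{equation}
so $\kappa_+-\kappa_-=O(m^{1/4})$. We write $\kappa$ for the $\kappa_j$ of the smaller bubble. It is the relative phase of the two bubbles. The next lemma shows that the energy bound confines it asymptotically to the right half plane.

\begin{lem}\label{l:neck}
Consider a sequence of states with $m\to0$, $\eps/m\to0$ and $\la_j/\la$ bounded, normalized so that $\xi_j=0$ and $R=1$. Along a subsequence, $\Phi$ converges locally in measure to a point $y\in\Sp^2$, and $\kappa\to\kappa_\infty$, where
\[
|\kappa_\infty|=1,\qquad 0\le\limsup K/\nu\ls\Re\kappa_\infty.
\]
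Moreover, there is $\xi$ with $1\le|\xi|\le\infty$ such that $\nu^{-1/2}\na(Q_++Q_-)\to\na W$ locally uniformly on $\C\setminus\{0,\xi\}$. Here $W$ is harmonic, and
\begin{equation}\label{hopf}
\p_zW\cdot\p_zW=-4\kappa_\infty z^{-2}(1-z/\xi)^{-2}.
\end{equation}
\end{lem}

\begin{proof}
Orient $\NN$ so that $j=+$. We have $\la=\sqrt\nu$ and $D^2=\mu/\la\ge1$. We may assume that $\nu^{-1/2}(\alpha_j,\beta_j)\to(\alpha,\beta)$, with $|\alpha||\beta|=2$. If $D$ is bounded, then $\mu\to0$, and we let $\xi=\lim\xi_{j'}$. If $D\to\infty$, we let $\xi=\infty$ and use \eqref{other}. In both cases the convergence holds with
\[
W=2\Re(-\alpha/\zeta+\beta\zeta),\qquad\zeta=z/(1-z/\xi).
\]
This gives \eqref{hopf}.

Subtract from $\Phi$ its mean over a fixed small annulus, and divide by $\sqrt\nu$. By \eqref{dec}, the result converges weakly in $H^1_{\rm loc}(\C\setminus\{0,\xi\})$ to some $w$ with $\na(w-W)\in L^2(\C)$, and $\Phi\to y$. From $\Phi\cdot\na\Phi=0$ we get $y\cdot\na w=0$. The two terms of $W$ have infinite energy at different points, so $\alpha$ and $\beta$ are tangent to $\Sp^2$ at $y$. Identify $T_y\Sp^2$ with $\C$. Since $\alpha$ and $\beta$ are isotropic, the first term of $W$ is a multiple of $1/\zeta$ or $1/\bar\zeta$, and the second is a multiple of $\zeta$ or $\bar\zeta$.

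By Fubini's theorem we can choose a small disc $\Omega=\{|\zeta|<r\}$ on whose boundary a subsequence converges weakly in $H^1$. Rescale $\zeta$ so that $r=1$, and let $c_n$ be the Fourier coefficients of $w|_{\p\Omega}$. By \eqref{bog} and \eqref{sig}, $a(\Omega)\to0$. Hence $a(\Omega)$ is the signed area covered on $\Omega^c$ by the extension $v$ in \eqref{fill}. Stokes' theorem gives $a(\Omega)/\nu\to-\pi\cf(y)\sum n|c_n|^2$. Passing to the limit in \eqref{bog}, we find
\[
\limsup\frac K{2\cf(y)\nu}+\int_{|\zeta|<1}|\p_{\bar\zeta}w|^2+\int_{|\zeta|>1}|\p_\zeta w|^2\le\pi\sum_{n<0}|n||c_n|^2.
\]
The integrals are finite, so $W=a_0/\zeta+b_0\bar\zeta$. Here $|a_0b_0|=2|\alpha||\beta|=4$, and $a_0\bar b_0=4\kappa_\infty$ by \eqref{hopf}. Thus $|\kappa_\infty|=1$.

A finite energy function $f$ with boundary coefficients $f_n$ satisfies $\int_{|\zeta|<1}|\p_{\bar\zeta}f|^2\ge\pi\sum_{n<0}|n||f_n|^2$. The same lower bound holds for $\int_{|\zeta|>1}|\p_\zeta f|^2$. Applying these to $w-a_0/\zeta$ and $w-b_0\bar\zeta$, we obtain
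\begin{align*}
\limsup\frac K{2\pi\cf(y)\nu}&\le|c_{-1}|^2-|c_{-1}-a_0|^2-|c_{-1}-b_0|^2\\
&=2\Re(a_0\bar b_0)-|c_{-1}-a_0-b_0|^2.\qedhere
\end{align*}
\end{proof}

\subsection{Motion of the parameters}
Put $\ell(t,s)=|\int_t^s(m+\eps)^{1/2}|$. If Lemma~\ref{l:static} applies at times $t$ and $s$, then
\begin{equation}\label{trans}
\la_j(s)+|\xi_j(s)-\xi_j(t)|\ls\la_j(t)+\ell(t,s),\qquad D(s)\ls D(t)+\ell(t,s).
\end{equation}
Indeed, test \eqref{flux} with a cutoff and use \eqref{KH} and \eqref{sig}. This shows that the energy of $Q_j(s)$ outside $B(\xi_j(t),2r)$ is $O(\eta_0+\la_j(t)^2/r^2+\ell/r)$. It is less than half the total when $r=C(\la_j(t)+\ell)$.

\begin{lem}\label{l:stab}
Let $T\ge1$, and let $\Phi$ be $\eta$-close at time $t$, with $\eta$ small depending on $T$. Then $\Phi$ exists for $|s-t|\le TR(t)$. There, with constants independent of $T$, we have $m(s)\approx m(t)$ and
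\begin{gather*}
|\alpha_j(s)-\alpha_j(t)|\ls\frac{T\la}{\sqrt L},\qquad|\beta_j(s)-\beta_j(t)|\ls\frac{T|\beta_j|}{\sqrt L}\qquad\text{if }\la_j\le L^2\la,\\
|\kappa(s)-\kappa(t)|+\Big|\frac{\nu(s)}{\nu(t)}-1\Big|+\Big|\frac{R(s)}{R(t)}-1\Big|\ls\frac T{\sqrt L}.
\end{gather*}
Quantities without an argument are evaluated at $t$.
\end{lem}

\begin{proof}
We argue under the bootstrap assumption that $m(s)/m(t)\in[C_1^{-1},C_1]$. The estimate for $\nu$ and \eqref{dec} improve it if $C_1$ is a large absolute constant. Lemma~\ref{l:bub} then excludes blow-up.

Under this assumption, $\|\Phi(s)-\Phi(t)\|+\ell(t,s)\ls T\la\ll D$, so $D(s)\approx D$. For every test function $\varphi$, \eqref{dec} gives
\begin{equation}\label{test}
\Big|\sum_\pm\int\varphi\,\p_z\big(Q_\pm(s)-Q_\pm(t)\big)\Big|\ls T\la\|\na\varphi\|+\sqrt m\,\|\varphi\|.
\end{equation}
Suppose that $\la_j\le L^2\la$. Take $\varphi=\theta\,(z-\xi_j)^2/|z-\xi_j|^2$, where $\theta$ is a radial cutoff to $\la_jm^{-1/16}\le|z-\xi_j|\le\la_jm^{-1/8}$. Then $\|\na\varphi\|\ls\sqrt L$ and $\|\varphi\|\ls\la_jm^{-1/8}$. By \eqref{other} and \eqref{trans}, the bubble $j'$ contributes $O(T\la_jm^{3/4})$. The bubble $j$ contributes
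\[
(\alpha_j(s)-\alpha_j(t))\int\theta|z-\xi_j|^{-2}+O(T^2\la_jm^{1/16}).
\]
The last integral is comparable to $L$. This proves the estimate for $\alpha_j$.

If $\mu\le L^2\la$, the estimate for $\beta_j$ now follows from \eqref{far} and \eqref{trans}. Otherwise $j$ is the smaller bubble at both times, and $R\le D/L$. Take for $\varphi$ a nonnegative bump on the annulus $|z-\xi_j|\approx r=R\sqrt L$. The bubble $j$ contributes $O(\la)$ to \eqref{test}, so
\[
|\beta_j(s)-\beta_j(t)|\ls\frac{T\la}{r^2}+\frac{\sqrt m}r+\frac rD\big(|\beta_j(s)|+|\beta_j(t)|\big).
\]
Since $|\beta_j|\approx\sqrt m/R$, this is the required estimate. The bounds for $\kappa$, $\nu$ and $R$ follow from \eqref{other}.
\end{proof}

Let $0\le\chi\le1$ be a radial cutoff, supported in $B_{1/2}$ and equal to $1$ near $0$. For $\la_j\le L^2\la$ consider the complex virial
\[
B_j=-\int\chi\Big(\frac{z-\xi_j}R\Big)(z-\xi_j)\,p\,dx.
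\]
Its imaginary part is a localized angular momentum. By \eqref{dec} and \eqref{other}, uniformly in $\chi$,
\begin{equation}\label{Bsize}
|B_j|\ls\sqrt K\,(\la_j\sqrt L+R\sqrt m)\ls\la_j\sqrt{LK}.
\end{equation}

\begin{lem}\label{l:step}
Given $\Lambda\ge1$ and $\delta>0$, one can choose $\chi$, $T$ and $\eta$ so that the following holds. Suppose that $\Phi$ is $\eta$-close and $\la_j\le2\Lambda\la$ at time $t$, and let $s=t+TR(t)$. Then, for some $k\ge0$ and $c_*\approx1$,
\[
\Big|\frac{B_j(s)-B_j(t)}{(s-t)\nu(t)}-k-c_*\kappa(t)\Big|\ls\delta.
\]
The implicit constants do not depend on $\Lambda$ or $\delta$.
\end{lem}

\begin{proof}
Choose $\chi$ with $|z||\na\chi|\le\delta$. It suffices to fix a large $T$ and to prove the claim along a subsequence of any sequence with $\eta\to0$. Normalize $t=0$, $\xi_j(0)=0$ and $R(0)=1$, and write $\nu=\nu(0)$. Apply Lemma~\ref{l:neck} at time $0$. By Lemma~\ref{l:stab} and \eqref{trans}, the convergence to $y$ and to $\na W$ holds uniformly on $[0,T]$.

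\emph{Frozen parameters.} Let $B(t)=-\int\chi zp$. By \eqref{cons},
\[
B'=\int\chi|\p_t\Phi|_\h^2+O(\delta\nu)+4\int z\,\p_{\bar z}\chi\,H.
\]
Write $\nu^{-1/2}\na\Phi=\na W+\na g$. On each compact subset of $\C\setminus\{0,\xi\}$, the $L^2$ norm of $\na g$ is eventually bounded by an absolute constant. So the part of $H$ that is quadratic in $g$ contributes $O(\delta\nu)$.

Let $\na\bar g$ be a weak limit of the time averages of $\na g$ over $[0,T]$. Then $\|\na\bar g\|\ls1$. The nonlinearity in the equation is $O(\nu)$ in $L^1_{\rm loc}(\C\setminus\{0,\xi\})$. Averaging the equation therefore gives $\|\Delta\bar g\|\ls1/T$, first away from $0$ and $\xi$, and then on $\C$ because points have zero capacity. Hence $\|\na\bar g\|_{L^4}\ls T^{-1/2}$, which controls the part of $H$ that is linear in $g$. The part that is quadratic in $W$ is computed from \eqref{hopf} and Cauchy's formula. Altogether,
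\begin{equation}\label{frozen}
\frac{B(T)-B(0)}{T\nu}=\frac1{T\nu}\int_0^T\!\!\int\chi|\p_t\Phi|_\h^2+16\pi\cf(y)\kappa_\infty+O(\delta)+O_{\chi,\Lambda}(T^{-1/2})+o(1).
\end{equation}

\emph{Motion of the center.} Let $P=\int\chi p=O(\sqrt\nu)$. Since $\xi_j(T)\to0$ and $R(T)\to1$,
\[
B_j(T)=B(T)+\xi_j(T)P(T)+o(\nu).
\]
By \eqref{cons}, $P'=O_{\chi,\Lambda}(\nu)$ and $(\int\chi ze)'=-\overline P+O_{\chi,\Lambda}(\nu)$. By \eqref{bog}, \eqref{dec} and \eqref{sig},
\[
\int\chi e=A+o(1),\qquad\int\chi ze=A\xi_j+O_\Lambda(\sqrt\nu).
\]
It follows that
\[
\xi_j(T)P(T)=-\frac1A\int_0^T|P|^2+O_\Lambda(\nu).
\]
For a unit vector $v$ we have $|\p_v\Phi|_\h^2\le e+2|H|$. So \eqref{KH} and the Cauchy--Schwarz inequality give $|P|^2\le(A+o(1))\int\chi|\p_t\Phi|_\h^2$. The first term on the right of \eqref{frozen} thus compensates for the motion of the center, up to $O_\Lambda(1/T)+o(1)$. Now take $T$ large.
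\end{proof}

\begin{prop}\label{p:mono}
There is $\eta_1>0$ with the following property. Let $\Phi$ be $\eta_1$-close on $I=[t_1,t_2]$, scaled so that $D(t_1)=1$. Put $Y=\la\sqrt{Lm}$. Then $D\approx1$ on $I$, and there is a function $M$ on $I$ with
\begin{equation}\label{M}
M'=m,\qquad|M|\ls Y\ls m\sqrt L.
\end{equation}
Moreover, for $0<\theta\le1$ and $t\in I$,
\begin{gather}
\int_Im^\theta\ls_\theta\sum_{\p I}Y^\theta L^{(1-\theta)/2},\label{int}\\
m(t)\ls\exp\big(-c\operatorname{dist}(t,\p I)^{2/3}\big),\label{upper}\\
\log\frac C{\mu(t)}\ls\log\frac C{\mu(t_1)}+(t-t_1)^{2/3}.\label{mulow}
\end{gather}
\end{prop}

\begin{proof}
By \eqref{trans}, $D\approx1$ as long as $\ell(t_1,t)$ is below a small constant. The estimate \eqref{int} with $\theta=\frac12$ improves this bound. So we may assume that $D\approx1$. Then $m\approx\la\mu$ and $m^{3/2}\ls Y\ls m\sqrt L$.

\emph{Step 1: a monotone quantity for each bubble.} Let $\Lambda$ be large and $\delta$ small, and take $\chi,T$ from Lemma~\ref{l:step}. Cover $I$ by successive steps from $t$ to $s=t+TR(t)$. There are finitely many, since $R\ge\la$ is bounded below on $I$ by \eqref{sig}. Choose a partition of unity $\theta_++\theta_-=1$ by Lipschitz functions of $\log(\la_+/\la_-)$, with $\theta_j=0$ for $\la_j\ge2\la_{j'}$. At the grid points define
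\[
M_j=\Re B_j+\gamma\,\Im\kappa\sum_\pm\theta_\pm\Im B_\pm.
\]
For $\eta_1$ small, Lemma~\ref{l:neck} gives $x:=\Re\kappa+\delta\ge\delta/2$, $K\ls\nu x$ and $\big||\kappa|-1\big|\le\delta$. Over one step, $\theta_\pm\Im\kappa$ changes by $O(T/\sqrt L)$. By \eqref{Bsize}, this changes $M_j$ by $O(\gamma T\la\sqrt{\nu x})=O(\gamma(s-t)\nu\sqrt x)$. If $\la_j\le2\Lambda\la$, Lemma~\ref{l:step} therefore gives
\[
\frac{M_j(s)-M_j(t)}{(s-t)\nu}\ge cx+c\gamma(\Im\kappa)^2-C\gamma\sqrt x-C\delta.
\]
This is at least $c'\gamma$, once $\gamma$ and then $\delta$ are fixed as small absolute constants.

Interpolate $M_\pm$ and $\la_\pm$ linearly between grid points. By Lemma~\ref{l:stab} and \eqref{trans}, this changes the scales by bounded factors only. We use the interpolated scales for the rest of this proof. With constants independent of $\Lambda$,
\begin{equation}\label{ode}
\begin{gathered}
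M_j'\gtrsim m\quad\text{and}\quad|M_j|\ls\la_j\sqrt{Lm}\qquad\text{where }\la_j\le\Lambda\la,\\
|\la_\pm'|\ls\sqrt{m/L}\qquad\text{where }\mu\le L\la.
\end{gathered}
\end{equation}

\emph{Step 2: integration.} Suppose that $\widetilde M'\gtrsim m$ and $|\widetilde M|\ls Y$ on an interval $I'$. Then
\[
m\gtrsim|\widetilde M|\,\big|\log|\widetilde M|\big|^{-1/2},\qquad mL\gtrsim|\widetilde M|\,\big|\log|\widetilde M|\big|^{1/2}.
\]
Use $\widetilde M$ as the variable of integration, and note that $|\log Y|\approx L$. This gives \eqref{int} on $I'$, and also
\begin{equation}\label{var}
\int_{I'}\sqrt{m/L}\ls\sum_{\p I'}Y^{1/2}L^{-1/4}\approx\sum_{\p I'}\la^{3/4}\mu^{1/4}.
\end{equation}

\emph{Step 3: exchanges of the two bubbles.} On a subinterval $I'$, start with the label $j$ of the smaller bubble. Follow $M_j$ until a time $s'$ when $\la_j=\Lambda\la_{j'}$. Then switch labels and continue in the same way.

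Let $s$ be the last time before such a switch at which $\la_+=\la_-$. On $[s,s']$, Step 2 applies to $M_{j'}$. By \eqref{ode} and \eqref{var}, $\mu(s')\ls\la(s)+\Lambda^{-3/4}\mu(s')$. Hence $\mu(s')\ls\la(s)$ and $m(s')\ls m(s)/\Lambda$, so that
\[
|M_+(s')|+|M_-(s')|\ls\Lambda^{-1/2}Y(s).
\]
On the other hand, one of the scales must change by a factor $2$ in $[s,s']$. By \eqref{ode} this takes time $\gtrsim(\la\sqrt{L/m})(s)$, so $\int_s^{s'}m\gtrsim Y(s)$.

The intervals $[s,s']$ are disjoint. For a large absolute $\Lambda$, the jumps at the switches are thus absorbed by the increase in \eqref{ode}. We conclude that $\int_{I'}m\le C\sum_{\p I'}Y$ for every $I'\subset I$. If $F'=m$, this says that $\sup(F-CY)\le\inf(F+CY)$. Subtracting from $F$ a constant between these two numbers gives \eqref{M}. Step 2 then gives \eqref{int}.

\emph{Step 4: rates.} Integrating $M'\gtrsim|M|\,|\log|M||^{-1/2}$ gives \eqref{upper} with $|M|$ in place of $m$. Away from $\p I$, Lemma~\ref{l:stab} gives $m^{3/2}\ls Rm\ls|M(t)|+|M(t+R)|$. This proves \eqref{upper}.

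Where $\mu\le L\la$, \eqref{ode} and $m\ls\mu^2$ show that $(\log(C/\mu))^{3/2}$ has bounded derivative. Let $[s,s']$ be the convex hull of the set where $\mu\ge L\la$. By \eqref{int},
\[
\ell(s,s')\ls\sum_{\{s,s'\}}\la^{3/4}\mu^{1/4}L^{1/2}\ls\sum_{\{s,s'\}}\mu L^{-1/4}.
\]
So \eqref{trans} shows that $\mu$ is constant up to a bounded factor on $[s,s']$. This proves \eqref{mulow}.
\end{proof}

\subsection{No return}
We need the compactness result \cite[Proposition 5.1]{ST2}. It says that if wave maps on a space-time cube have sufficiently small energy and satisfy $\p_t\Phi_n\to0$ in $L^2$, then a subsequence converges strongly in $H^1$ on a smaller concentric cube.

\begin{lem}\label{l:kin}
Suppose that $m\ge\eta$ on an interval $I$, and that at one endpoint some ball of radius $|I|$ contains energy at least $c_0>0$. Then $\int_IK\ge c(\eta,c_0)|I|$.
\end{lem}

\begin{proof}
Otherwise there is a sequence with $I=[0,1]$ and $\int_IK\to0$. Choose $t_n\in[\frac14,\frac34]$ at which the maximal function of $1_IK$ tends to zero. By \eqref{cons}, some ball of radius $2$ contains energy at least $c_0/2$ at time $t_n$.

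Fix a small $e_0>0$, and choose $r_n\le2$ so that the largest energy in a ball of radius $r_n$ at time $t_n$ is $e_0$. Rescale such a ball to $B_1$, and move $t_n$ to $0$. For $|t|\le\frac18$, the rescaled maps have energy at most $e_0$ in every ball of radius $\frac12$, and $\p_t\Phi_n\to0$ in $L^2$. A subsequence converges in $H^1_{\rm loc}$ to a time-independent harmonic map. The limit is nonconstant, since $B_2$ contains energy at least $e_0$ at each of these times. This contradicts Lemma~\ref{l:bub}.
\end{proof}

\begin{prop}\label{p:pass}
For each small $\eta>0$ there is $\eta'\in(0,\eta)$ such that the following holds whenever $\eps\le\eta\eta'$.
\begin{enumerate}
\item If $m\le\eta'$ at two times, then $m<\eta$ between them.
\item Let the data range over a compact set on which $m\ge\eta$. Then the first positive time at which $m=\eta'$, if there is one, is uniformly bounded.
\end{enumerate}
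\end{prop}

\begin{proof}
Consider an interval $I=[t_0,t_1]$ on which $m\ge\eta'$, with $m(t_1)=\eta'$ and $\max_Im\ge\eta$. For (1) we must exclude the case $m(t_0)=\eta'$. For (2) we take $t_0=0$ and must bound $t_1$.

Let $\eta''=\eta/C$ with $C$ large, and let $\eta'<\eta''$. Call a component of $I\cap\{m>\eta''\}$ an \emph{excursion} if $m$ reaches $\eta$ on it. There are finitely many; let $b$ be their total length. Each has an endpoint where $m=\eta''$. By Lemma~\ref{l:stab}, its length is at least the value of $R$ at any such endpoint, and there $R\ge\la$ and $R\gtrsim_\eta D$. Every complementary interval is $\eta$-close and adjoins an excursion. Proposition~\ref{p:mono} and Lemma~\ref{l:kin} therefore give
\[
\ell(t_0,t_1)+D(t_1)\ls_\eta b,\qquad\int_{\rm excursions}K\ge c_\eta b.
\]
By \eqref{cons} and \eqref{dec}, if $\eta'$ is small, there is a fixed ball of radius $C_\eta b$ outside which the energy is at most $c_\eta/2$ throughout $I$. In case (1), translate its center to $0$. In case (2), we may assume that $b$ is large. The ball then meets a fixed bounded set, by compactness of the data, so we may enlarge it and center it at $0$.

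Let $\chi=1$ on this ball, with $|z||\na\chi|\le\delta$ and with support of radius $C_{\eta,\delta}b$. Put $V=-\Re\int\chi zp$. By \eqref{cons} and \eqref{KH}, $V'\ge\int\chi|\p_t\Phi|_\h^2-C\delta\sqrt m$. Hence
\[
c_\eta b\le C_\eta\delta b+C_{\eta,\delta}b\sqrt{\eta'}+|V(t_0)|.
\]
Choose $\delta$ and then $\eta'$ small. In case (1), $|V(t_0)|\le C_{\eta,\delta}b\sqrt{\eta'}$, which is a contradiction. In case (2), $|V(0)|=o(b)$ as $b\to\infty$, uniformly over the data. So $b$ is bounded, and so is $t_1\le\ell(0,t_1)/\sqrt{\eta'}$.
\end{proof}

\subsection{One bubble cannot collapse alone}
The next proposition is the step in which smoothness of the data is decisive.

\begin{prop}\label{p:obs}
Let $X\ge2$, and let $\Phi$ be $\eta_1$-close on $[t_0-1/X,t_0]\subset[0,T_+)$. Let $\xi$ be the center of the smaller bubble at time $t_0$. Suppose that $t_0$, $D(t_0)$, $1/\mu(t_0)$, and the $C^2\times C^1$ norm of $(\Phi_0,\Phi_1)$ on $B(\xi,t_0+1)$ are all at most $X$. Then $m(t_0)\ge X^{-C}$, where $C$ depends only on $(\NN,\h)$.
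\end{prop}

\begin{proof}
Let $\delta=X^{-n}$ with $n$ large. In this proof, $f\lx g$ means $f\le X^Cg$ with $C$ independent of $n$. Translate $(t_0,\xi)$ to the origin, so that the data are given at time $-t_0$. Suppose for a contradiction that $m(0)\le\delta^{100}$. Orient $\NN$ so that $Q_+(0)$ is the smaller bubble. Put
\[
\Phi^*=Q_-(0),\qquad w=\Phi-\Phi^*.
\]

\emph{Step 1: the last moments.} We have $\la_+(0)\lx\delta^{100}$ and $m\lx\la_+$. Also $\la_+(t)\ls\la_+(0)+\ell(t,0)$ by \eqref{trans}. Integrating the resulting differential inequality for $\ell$ gives
\begin{equation}\label{last}
\ell(t,0)+\la_++|\xi_+|+m\lx\delta^2,\qquad\la_-\approx\mu(0),\qquad\text{for }-2\delta\le t\le0.
\end{equation}
On this interval \eqref{M} gives $|M|\lx m^{3/2-\theta}$, with $\theta=10^{-3}$. Therefore
\[
\delta=\int_{t=-\delta}^{t=0}\frac{dM}m\lx m(-\delta)^{1/2-\theta}+m(0)^{1/2-\theta},
\]
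so $m(-\delta)\gtrsim_X\delta^{2.02}$. Let $\tau=R(-\delta)$. Since $m(0)\ll m(-\delta)$, Lemma~\ref{l:stab} shows that $\tau<\delta$. Thus
\begin{equation}\label{tau}
\la_+(-\delta)\gtrsim_X\delta^{2.02},\qquad\delta^{1.01}\lx\tau<\delta.
\end{equation}

\emph{Step 2: bounds near the backward light cone.} By \eqref{dec} and Poincar\'e's inequality, $w(0)$ is within $X^C\delta^{50}$ of a constant vector in $L^2(B_{4X})$. Both $\Phi$ and $\Phi^*$ have unit length, and $\Phi^*$ covers a hemisphere on $B(\xi_-,\la_-)\subset B_{4X}$. So that constant is $\lx\delta^{50}$, and $\|w(0)\|_{L^2(B_{4X})}\lx\delta^{50}$.

By \eqref{flux}, $\int_{|x|>r+t'-t}\sigma_+(t)\le\int_{|x|>r}\sigma_+(t')$ for $t\le t'$. We use this with $(t',r)=(0,\delta^2)$ and with $(t',r)=(-2\delta,\delta/2)$, together with \eqref{sig}. This gives the bounds on $\p_tw=\p_t\Phi$ in
\begin{equation}\label{L2}
\begin{aligned}
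\|\p_tw\|+\|w\|&\lx\delta^{50}&&\text{on }\{|t|+\delta^2<|x|<4X\},\\
\delta\|\p_tw\|+\|w\|&\lx\delta^2&&\text{on }\{|t|-\tfrac32\delta<|x|<4X\},\quad t\le-2\delta.
\end{aligned}
\end{equation}
For $t\ge-2\delta$, the second line holds on all of $B_{4X}$ by \eqref{last}. The bounds on $w$ follow by integrating in time, up to $0$ in the first line and up to $t+2\delta$ in the second.

To bound $\na w$ we use the relative energy, as in Struwe \cite{Str}. Let tildes denote composition with an isometric embedding of $\NN$ into a Euclidean space, and put $\tilde w=\tilde\Phi-\tilde\Phi^*$. Since $\Box\tilde\Phi\perp\p_t\tilde\Phi$,
\[
\p_t\big(\tfrac12|\p\tilde w|^2-\Delta\tilde\Phi^*\cdot\tilde w\big)=\operatorname{div}(\p_t\tilde w\cdot\na\tilde w).
\]
As $\Delta\tilde\Phi^*$ is normal to $\NN$, we have $|\Delta\tilde\Phi^*\cdot\tilde w|\lx|w|^2$. For a weight $\varphi\ge0$ with $\p_t\varphi\ge|\na\varphi|$, and for $t<t'$, it follows that
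\[
\int\varphi|\p w|^2(t)\lx\int\varphi(|\p w|^2+|w|^2)(t')+\int\varphi|w|^2(t)+\int_t^{t'}\!\!\int\p_t\varphi\,|w|^2.
\]
Let $\varphi$ be a product of two factors. One falls from $1$ to $0$ as $|x|+|t|$ goes from $3X$ to $4X$. The other rises from $0$ to $1$ as $|x|-|t|$ crosses $[\delta^2,2\delta^2]$. With $t'=0$ we obtain $\|\varphi^{1/2}\p w\|\lx\delta^{49}$. In particular,
\begin{equation}\label{out}
\|\p w\|+\|w\|\lx\delta^{49}\quad\text{on }\{|t|+2\delta^2<|x|<2X\}.
\end{equation}
Since $|\na Q_-(t)|+|\na\Phi^*|\lx1$, \eqref{dec} and \eqref{last} give
\begin{equation}\label{in}
\|\p_tw\|+\|\na(w-Q_+)\|\lx\delta\quad\text{on }B_{3\delta},\qquad-2\delta\le t\le0.
\end{equation}
Now let the second factor rise across $[-\frac32\delta,-\delta]$ instead, and take $t'=-2\delta$. We get
\begin{equation}\label{strip}
\|\p w\|\lx\delta\quad\text{on }S_t=\big\{\big||x|-|t|\big|\le\delta\big\},\qquad-t_0\le t\le-2\delta.
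\end{equation}
At the initial time, \eqref{out} and the $C^2\times C^1$ bound give the stronger pointwise estimate
\begin{equation}\label{init}
|w|+\delta|\p w|\lx\delta^2\quad\text{on }S_{-t_0}.
\end{equation}

\emph{Step 3: a test wave.} The equation for $w$ has the form
\[
\mathcal Lw:=\p_t^2w-\Delta w+b^l\p_lw,\qquad|\mathcal Lw|\lx|w|+|\p w|^2.
\]
The matrices $b^l(x)$ satisfy $|b|\ls|\na\Phi^*|$, and their first two derivatives are $\lx1$. For $v=(\cos\vartheta,\sin\vartheta)$, let the matrix $Z_v(x)$ solve
\[
2v\cdot\na Z_v+Z_v\,b^lv_l=0,\qquad Z_v=I\ \text{ on }\{x\cdot v=0\}.
\]
The integral of $|\na\Phi^*|$ over any line is bounded. So $Z_v$ and its first two derivatives are $\lx1$ on $B_{2X}$.

Let $g$ increase from $0$ to $1$ on $[-\delta,-\delta+\tau]$ and be constant on either side, with $|g^{(k)}|\ls\tau^{-k}$. Put
\[
\YY(t,x)=\int_0^{2\pi}Z_v(x)\,g(t+x\cdot v)\,e^{i\vartheta}d\vartheta,\qquad\mathcal L^*\YY=\p_t^2\YY-\Delta\YY-\p_l(\YY b^l).
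\]
The terms containing $g'$ and $g''$ cancel in $\mathcal L^*\YY$. Therefore
\[
|\YY|+\tau|\p_t\YY|+|\mathcal L^*\YY|\lx\big|\{\vartheta:x\cdot v\ge|t|-\delta\}\big|.
\]
The right side vanishes for $|x|<|t|-\delta$, and it is $O((\delta/|t|)^{1/2})$ on $S_t$. Taylor expansion at $x=0$ gives $|\YY|\lx|x|/\tau$ and
\begin{equation}\label{taylor}
\YY=\pi g'(t)zI+\YY_1,\qquad|\YY_1|+|x||\na\YY_1|\lx|x|+|x|^2/\tau^2.
\end{equation}

Let $r=\delta^{3/2}$. Let $\psi$ be a radial cutoff which rises from $0$ to $1$ on $\mathcal A=\{r<|x|<2r\}$, and returns to $0$ on $\{t_0+\frac12<|x|<t_0+1\}$. Integrate by parts on $[-t_0,0]\times\R^2$:
\begin{multline}\label{dual}
\iint\p_l\psi\,\big(\YY\p_lw-\p_l\YY\,w-\YY b^lw\big)\\
=\iint\psi\big(\YY\mathcal Lw-(\mathcal L^*\YY)w\big)-\Big[\int\psi(\YY\p_tw-\p_t\YY\,w)\Big]_{-t_0}^0.
\end{multline}

\emph{Step 4: comparison of the two sides.} The region in \eqref{out} contributes $\lx\delta^{40}$ to each term. This covers the outer edge of $\psi$ and the boundary term at $t=0$. By \eqref{init}, the boundary term at $-t_0$ is $\lx\delta^{7/2}/\tau$. By \eqref{L2} and \eqref{strip}, the strips $S_t$ with $t\le-2\delta$ contribute $\lx\delta^{5/2}$ to the double integral on the right. By \eqref{last} and \eqref{in}, the times $t\ge-2\delta$ contribute
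\[
\lx\delta\Big(\delta^2+\int_{|x|>r}\frac{\delta^4}{|x|^4}\frac{|x|}\tau\,dx\Big)\ls\frac{\delta^{7/2}}\tau.
\]

On the left, the annulus $\mathcal A$ matters only for $t\ge-2\delta$. There $\|\na w\|_{L^2(\mathcal A)}+\|w\|_{L^2(\mathcal A)}/r\lx\delta^{1/2}$. So the terms containing $\YY_1$ or $b$ are $\lx\delta^{9/2}/\tau^2$. Next let $W=-2\Re(\alpha_+(t)/z)$. By \eqref{last} and \eqref{in}, $\|\na(w-W)\|_{L^2(\mathcal A)}\lx\delta$. The functional
\[
f\mapsto\int_{\mathcal A}\na\psi\cdot(z\na f-f\na z)
\]
vanishes on constants, so it is $O(r\|\na f\|_{L^2(\mathcal A)})$. Its value at $W$ is $4\pi\alpha_+(t)$. Thus \eqref{taylor} and \eqref{dual} give
\[
\Big|\int g'(t)\alpha_+(t)\,dt\Big|\lx\frac{\delta^{9/2}}{\tau^2}\lx\delta^{2.48}.
\]
By Lemma~\ref{l:stab}, the left side is comparable to $\la_+(-\delta)$. This contradicts \eqref{tau} if $n$ is large.
\end{proof}

We can now prove the main theorem.

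\begin{proof}[Proof of Theorem~\ref{t:main}]
First let $\eps=0$, with arbitrary smooth finite energy data. By Lemma~\ref{l:static}, $m(0)>0$. Lemma~\ref{l:bub} and Proposition~\ref{p:pass}(1) show that $m\to0$ in any direction in which $\Phi$ does not scatter. They also show that this cannot happen in both directions. Suppose that $T_+<\infty$. By Proposition~\ref{p:mono} and \eqref{trans}, the quantities $D$, $|\xi_\pm|$ and $1/\mu$ stay bounded as $t\to T_+$. Proposition~\ref{p:obs} then bounds $m$ from below, a contradiction. The same argument applies to $T_-$.

Now let the data lie in $\KK$, and allow constants to depend on $\KK$. By compactness and Lemma~\ref{l:static}, there is a small $\eta\le\eta_1$ such that $m\ge\eta$ on $\KK\cap\{\E\le2A+\eta\}$. Take $\eta'$ from Proposition~\ref{p:pass}, and let $\eps\ll\eta\eta'$. Statement (1) follows as before.

Suppose that $\Phi$ does not scatter forward, and let $t_1$ be the first positive time with $m=\eta'$. By Proposition~\ref{p:pass}, $t_1\ls1$ and $m<\eta$ on $[t_1,T_+)$.

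The possible states at time $t_1$ form a precompact set in the energy norm. To see this, take a sequence for which the data and the times $t_1$ converge. By continuous dependence, the limiting solution has $m\ge\eta'$ before the limiting time. By Lemma~\ref{l:bub} it extends past that time, and continuous dependence gives the claim. It now follows from \eqref{sig} that $\la_\pm(t_1)\approx D(t_1)\approx1$.

If $\eps>0$, let $t_*\in(t_1,T_+)$ be the first time with $m=\eps/\eta_1$; it exists by Lemma~\ref{l:bub}. If $\eps=0$, let $t_*=T_+=\infty$. Then $\Phi$ is $\eta_1$-close on $[t_1,t_*)$, and there Proposition~\ref{p:mono} gives
\[
D\approx1,\qquad\mu(t)\ge e^{-C(1+t)^{2/3}}.
\]
Apply Proposition~\ref{p:obs} with $X=C(1+t)/\mu(t)$, or Lemma~\ref{l:stab} if $t$ is near $t_1$. We obtain
\begin{equation}\label{final}
m(t)\gtrsim\Big(\frac{\mu(t)}{1+t}\Big)^C\ge e^{-C'(1+t)^{2/3}},\qquad t_1\le t<t_*.
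\end{equation}
For $\eps>0$, letting $t\to t_*$ gives $t_*\ge2T_\eps$ if $c$ is small. With time reversal, this proves (2).

For $t_1\le t<T_\eps$, \eqref{upper} gives $m(t)\ls e^{-ct^{2/3}}$. By \eqref{dec} and \eqref{final},
\[
m\ls\la\le\mu\ls(1+t)m^{1/C}.
\]
Together with \eqref{dec} and $D\approx1$, these bounds prove (3).
\end{proof}

\section{Failure of scattering at the threshold}\label{s:ex}

In this section $\NN$ is the round unit sphere and $\eps=0$. We let two very small bubbles grow, and then pass to a limit with time reversed. The main task is to bound all derivatives uniformly.

In a holomorphic stereographic coordinate on $\Sp^2$, take the data
\[
\Phi_0=\frac{\la_0\,\varphi(\delta_0x)}{s(x_1)+ix_2-1},\qquad\Phi_1=0,\qquad\la_0\to0.
\]
Here $\varphi$ is a radial cutoff equal to $1$ on $B_1$. The function $s$ is smooth and even, with $|s'|\le1$ and $s(x_1)=|x_1|$ for $|x_1|\ge\delta_0$. The data are even in $x_1$, so they have degree zero.

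On the half plane $\Pi=\{x_1>0\}$, the ground state $\la_0/(z-1)$ has energy at most $4\pi-c\la_0^2$. The modifications cost $O(\delta_0\la_0^2)$. So for a fixed small $\delta_0$ we have $\E\le8\pi-c\la_0^2$. The solution is global, and \eqref{bog} gives
\[
m(t)\gtrsim\la_0^2\approx m(0)\qquad\text{for all }t.
\]
Fix a small $\eta\le\eta_1$. By \eqref{int}, there is a first time $t_\eta<\infty$ with $m=\eta$.

On $[0,t_\eta]$ the centers $\xi_\pm$ stay near $\pm1$, by \eqref{trans} and \eqref{int}. Evenness and \eqref{sig} give $\la_+\approx\la_-\approx\sqrt m$. Hence $R\approx1$, and $\la$ changes by a bounded factor on unit time intervals.

We write $f\lp g$ if, for every $\theta>0$, we have $f\le\la^{-\theta}g$ whenever $\la=\la(t)$ is small enough, uniformly in $\la_0$. By \eqref{int},
\begin{equation}\label{past}
\sup_{[0,t]}\la\lp\la(t),\qquad\int_0^t\la^\theta\lp\la(t)^\theta\quad(0<\theta\le2).
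\end{equation}
In applications of H\"older's inequality, $1+$, $2+$ and $\infty-$ denote exponents sufficiently close to $1$, $2$ and $\infty$, depending on the allowed loss.

Let $\bD$ be the covariant derivative on $\Phi^*T\Sp^2$; without a subscript it is the spatial gradient. Put $\bD_z=\frac12(\bD_1-\ii\bD_2)$ and $\bD_{\bar z}=\frac12(\bD_1+\ii\bD_2)$. Since $[\bD_1,\bD_2]=-\ii J$,
\begin{equation}\label{boch}
4\bD_{\bar z}\bD_z=\bD^2-J,\qquad4\bD_z\bD_{\bar z}=\bD^2+J,
\end{equation}
where $\bD^2=\bD_1^2+\bD_2^2$. Define
\[
\phi_j=\bD_t^j\p_t\Phi,\qquad g_j=\bD_t^j\na\Phi,\qquad u_j=\tfrac12\bD_t^j(\p_1\Phi+\ii\p_2\Phi).
\]
Let $[\phi gv]_j$ denote a sum of trilinear terms in $\phi_a,g_b,v_c$ with $a+b+c=j$ and with parallel coefficients. It is zero if $j<0$. The equation is $\phi_1=\operatorname{div}g_0=4\bD_zu_0$, and commuting derivatives gives
\begin{equation}\label{sys}
\begin{aligned}
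g_{j+1}&=\bD\phi_j+[\phi g\phi]_{j-1},&\qquad\phi_{j+1}&=\operatorname{div}g_j+[\phi gg]_{j-1},\\
u_{j+1}&=\bD_{\bar z}\phi_j+[\phi g\phi]_{j-1},&\phi_{j+1}&=4\bD_zu_j+[\phi gu]_{j-1},
\end{aligned}
\end{equation}
as well as $\operatorname{curl}g_j=[\phi gg]_{j-1}$.

Fix a cutoff $\chi$ supported in $B(1,\frac12)$ and equal to $1$ on $B(1,\frac14)$. Put
\[
N_j^2=\int_\Pi|\phi_j|^2+4\chi|u_j|^2+(1-\chi)|g_j|^2.
\]
From now on, norms are taken over $\Pi$. Note that $\|u_j\|\ls N_j$.

\begin{prop}\label{p:high}
For every $k\ge0$ we have $N_k\lp\la$. Moreover $\|\p^{k+1}\Phi\|\le\la^{-C_k}$ when $\la$ is small enough, uniformly in $\la_0$.
\end{prop}

\begin{proof}
The case $k=0$ follows from Lemma~\ref{l:static}. Let $k\ge1$, and assume the result for smaller indices. Near $z=1$ the data are those of a static solution, so $N_k(0)\ls\la_0$. We work under the bootstrap assumption $N:=N_k\le1$.

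\emph{Step 1: elliptic estimates.} Let $h=\Phi-Q_+-Q_-$. From $\Delta\Phi=\phi_1-|\na\Phi|^2\Phi$ and $\|\na h\|\ls\la$ we get
\[
\|\na^2\Phi\|\ls\la^{-1}+\la\,(\|\na^2\Phi\|+\la^{-1}).
\]
Hence $\|\na^2\Phi\|\ls\la^{-1}$, and $\|\na h\|_{L^4}+\|u_0\|_{L^4}\ls1$. Let $r=\min(1,\la+|x-\xi_+|)$ on $\Pi$, extended evenly. Since $|\na Q_\pm|\ls1/r$ on $\Pi$,
\begin{equation}\label{pot}
\int|J||v|^2\ls\|v/r\|^2+\|v\|\|\bD v\|.
\end{equation}
We claim that, for $j<k$ and each fixed $\zeta\in C_c^\infty(\Pi)$,
\begin{equation}\label{ell}
\begin{gathered}
\|rg_j\|\lp\la,\qquad\|\bD\phi_j\|+\|g_{j+1}\|+\|\bD(rg_j)\|\lp1,\\
\|\bD(\zeta u_j)\|\lp\la+N_{j+1}.
\end{gathered}
\end{equation}
By the Gagliardo--Nirenberg inequality these bounds imply, for $2\le q<\infty$,
\begin{equation}\label{Lq}
\|\phi_j\|_{L^q}+\|rg_j\|_{L^q}\lp\la^{2/q},\qquad\|\zeta u_j\|_{L^q}\lp\la+N_{j+1}.
\end{equation}

We prove \eqref{ell} by induction on $j$, starting from $\|rg_0\|\ls\la\sqrt L$. Since $r\ge\la$, \eqref{Lq} for smaller indices gives
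\[
\|r[\phi g\phi]_{j-1}\|+\|r^2[\phi gg]_{j-1}\|+\|\zeta[\phi gu]_{j-1}\|\lp\la.
\]
Let $\varpi$ be either $r$ or the constant $\la$. Apply the second identity in \eqref{boch} to $\zeta\varpi\phi_j$, where $\zeta=1$ on the support of $\chi$, and use \eqref{sys} and \eqref{pot}. Off that support, use the definition of $N_{j+1}$. We find
\[
\|\varpi\bD\phi_j\|+\|\varpi g_{j+1}\|\lp\la+\|\varpi\|_{L^\infty}N_{j+1}.
\]
The choice $\varpi=\la$ bounds $\bD\phi_j$ and $g_{j+1}$. The choice $\varpi=r$ bounds $rg_{j+1}$ when $j+1<k$.

The divergence and curl of $rg_j$ are $\lp1$ in $L^2$. So the div-curl identity on $\R^2$ and \eqref{pot} bound $\bD(rg_j)$. Finally, $J\ge-|u_0|^2$. The first identity in \eqref{boch} thus gives $\|\bD v\|^2\ls\|\bD_zv\|^2+\|v\|^2$ for $v=\zeta u_j$. This completes the proof of \eqref{ell}.

We also have
\begin{equation}\label{crude}
\|\p^i\Phi\|\ls\la^{-C},\qquad1\le i\le k+1.
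\end{equation}
This is already known for $i\le2$. For $i\ge3$, use the equation to exchange pairs of spatial derivatives for time derivatives. This bounds $\|\p^i\Phi\|$ by $\|\phi_{i-1}\|+\|g_{i-1}\|$ and by products of lower derivatives of total order $i$. By induction the products are $O(\la^{-C}(1+\|\p^i\Phi\|^{1/2}))$, and \eqref{crude} follows.

For the next two steps fix $0<\delta\le\frac1{10}$ and a time interval $I$ of length at most $1$. Let $\rho$ be the value of $\la^\delta$ at its left endpoint. Fix $\zeta$ equal to $1$ on the support of $\chi$, and put
\[
U=\zeta u_{k-1},\qquad N_I=\sup_IN+\la/\rho^2,\qquad\xi=\int\chi xe\Big/\int\chi e.
\]
By \eqref{cons}, $|\xi'|\ls\la$. By \eqref{dec} and the radial symmetry of $|\na Q_+|$, we have $|\xi-\xi_+|\ls\la^2\sqrt L$.

\emph{Step 2: a Morawetz estimate.} We show that
\begin{equation}\label{mor}
\int_I\|\bD U\|_{L^2(B(\xi,\rho))}^2\,dt\lp\rho N_I^2.
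\end{equation}
Let $\widetilde Q$ be the translate of $Q_+$ with center $\xi$. With $d=|x-\xi|$, its Jacobian is $J_0=4\la_+^2/(\la_+^2+d^2)^2$. We have
\[
|J-J_0|\ls(|\na\Phi|+|\na\widetilde Q|)(|\na(\Phi-\widetilde Q)|+|u_0|).
\]
The last factor is $\lp\la$ in $L^2$, hence also in $L^{2+}$. So $\|r(J-J_0)U\|\lp\la$ by \eqref{Lq}. By \eqref{boch} and \eqref{sys},
\[
\bD_t^2U=(\bD^2-J_0)U+f_1+f_2,
\]
where
\[
f_1=(J_0-J)U+\zeta[\phi g\phi]_{k-1}+\zeta\bD_{\bar z}[\phi gu]_{k-2},\qquad f_2=-[\bD^2,\zeta]u_{k-1}.
\]
Here $\|f_2\|\lp\la+N$, and $f_2$ is supported where $r\approx1$. Also $\|rf_1\|\lp\la$. For the last term of $f_1$, put the differentiated factor in $L^{2+}$, by interpolating \eqref{ell} with \eqref{crude}, and put the other two factors in $L^{\infty-}$.

Let $\mathsf a=(\rho^2+d^2)^{1/2}$ and $\mathcal MU=\na\mathsf a\cdot\bD U+\frac12(\Delta\mathsf a)U$. Integration by parts gives
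\begin{multline*}
-\frac d{dt}\int\langle\bD_tU,\mathcal MU\rangle\\
\ge\int\Big(\na^2\mathsf a(\bD U,\bD U)-\tfrac12\na\mathsf a\cdot\na J_0|U|^2-\frac d{\mathsf a}J_0|U||\bD_{\rm ang}U|\Big)-\mathrm{Err}.
\end{multline*}
Here $\bD_{\rm ang}$ is the derivative in the unit angular direction about $\xi$; its term comes from $[\bD_1,\bD_2]$. On the support of $U$ we have $|\na\mathsf a|\ls r/\rho$ and $\Delta\mathsf a\ls1/\rho$. Also $\|U/r\|\lp\la+N$. So the terms in $\mathrm{Err}$ are bounded, in the sense of $\lp$, as follows:
\begin{itemize}
\item $f_1$, and the replacement of $J$ by $J_0$ in the commutator, give $\la(\la+N)/\rho$;
\item $f_2$ gives $(\la+N)^2$, and $\Delta^2\mathsf a\,|U|^2$ gives $\la^2/\rho^3$;
\item $[\bD_t,\bD]=O(|\phi_0||g_0|)$ and the motion of $\xi$ give $\la(\la+N)^2/\rho^2$.
\end{itemize}
Thus $\mathrm{Err}$ and $\int\langle\bD_tU,\mathcal MU\rangle$ are both $\lp N_I^2$ in absolute value.

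The main integrand is positive. Indeed,
\begin{gather*}
\na^2\mathsf a(\bD U,\bD U)=\frac{\rho^2}{\mathsf a^3}|\bD_{\rm rad}U|^2+\frac1{\mathsf a}|\bD_{\rm ang}U|^2,\\
-\tfrac12\na\mathsf a\cdot\na J_0=\frac{2d^2J_0}{\mathsf a(\la_+^2+d^2)}\ge\frac{d^2J_0^2}{2\mathsf a},\\
dJ_0|U||\bD_{\rm ang}U|\le\tfrac23|\bD_{\rm ang}U|^2+\tfrac38d^2J_0^2|U|^2.
\end{gather*}
So it is nonnegative everywhere, and $\gtrsim|\bD U|^2/\rho$ on $B(\xi,\rho)$. This proves \eqref{mor}.

\emph{Step 3: the energy estimate.} Differentiate $N^2$ using \eqref{sys}. Evenness removes the boundary term on $\p\Pi$, and we obtain
\begin{align*}
\tfrac12(N^2)'={}&-\int\langle\phi_k,\ii\na^\perp\chi\cdot g_k\rangle+\int(1-\chi)\big(\langle\phi_k,[\phi gg]_{k-1}\rangle+\langle g_k,[\phi g\phi]_{k-1}\rangle\big)\\
&+\int\chi\big(\langle\phi_k,[\phi gu]_{k-1}\rangle+\langle u_k,[\phi g\phi]_{k-1}\rangle\big).
\end{align*}
Call a term \emph{harmless} if it is $\lp\la(\la+N)$, or is the time derivative of such a quantity.

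The second integral is harmless by \eqref{Lq}, since $r\approx1$ on its domain. In the first we may replace $g_k$ by $\bD\phi_{k-1}$. The operator $\ii\na^\perp\chi\cdot\bD$ is symmetric. So, up to a harmless commutator, this integral is half the derivative of $\int\langle\phi_{k-1},\ii\na^\perp\chi\cdot\bD\phi_{k-1}\rangle$, and it is harmless too.

In the third integral, the first term is harmless except when the factor $u$ has index $k-1$. That case is bounded by
\[
\Xi=\int\chi|\phi_0||g_0||U||\phi_k|.
\]
In the second term, write $u_k=\bD_tU$ and move the time derivative. By \eqref{Lq}, $[\phi g\phi]_{k-1}$ is $\lp\la$ in $L^{1+}$. By \eqref{ell} and \eqref{Lq}, so are the terms of its derivative that do not contain $\phi_k$. Paired with $U\in L^{\infty-}$, all of these are harmless. The remaining terms are again $O(\Xi)$.

By \eqref{sys}, $\phi_k-4\bD_zU$ is $\lp\la$ in $L^2(B(\xi,\rho))$. Also $\|\phi_0g_0\|_{L^{2+}}\lp1$, and outside that ball this norm is $\lp\la/\rho$. Hence
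\[
\Xi\lp(\la+N)\big(\|\bD U\|_{L^2(B(\xi,\rho))}+\la+\la N/\rho\big).
\]
By \eqref{mor}, the oscillation of $N^2$ on $I$ is therefore $\lp\rho^{1/2}N_I^2$. For $\la$ small this gives
\[
\sup_IN^2\le(1+\la^{\delta/4})\,N^2(\min I)+\la^{2-4\delta}.
\]
Iterate over consecutive unit intervals and use \eqref{past}. We obtain $N\lp\la^{1-2\delta}$. This closes the bootstrap, and $\delta$ may be taken arbitrarily small. With \eqref{crude}, the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ex}]
Decrease $\eta$ so that the derivative bounds of Proposition~\ref{p:high} with $k\le3$ hold on all of $[0,t_\eta]$. Put $\Psi_{\la_0}(t)=\Phi(t_\eta-t)$. Since $m$ changes by a bounded factor on unit intervals, $t_\eta\to\infty$ as $\la_0\to0$. For the same reason, and by \eqref{upper}, these solutions satisfy
\[
e^{-C(1+t)}\le m(t)\ls e^{-ct^{2/3}},\qquad0\le t\le t_\eta/2.
\]
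Their derivatives of orders $1$ to $4$ are thus bounded in $L^2$, locally uniformly in $t\ge0$. For each $k$, the same holds up to order $k+1$ once $t$ exceeds a time depending only on $k$.

A subsequence converges in $C^2_{\rm loc}$ to a wave map $\Psi$ on $[0,\infty)\times\R^2$. By persistence of regularity, applied backward from large times, $\p\Psi(0)\in\bigcap_kH^k$. The map $\Psi$ is even in $x_1$, so it has degree zero. Its energy is at most $8\pi$. By Theorem~\ref{t:main} it extends smoothly to $\R^{1+2}$.

Let $\Omega=B(1,\frac12)$. By \eqref{dec}, the trace theorem and \eqref{fill}, each approximating solution satisfies $|a(\Omega)|+[\Psi_{\la_0}]_\Omega^2\ls m$. The left side passes to the limit, so for $\Psi$ it tends to zero as $t\to\infty$. Hence $m(t)\to0$, and \eqref{bog} forces $\E=8\pi$.

Finally, the $S$-norm contains the Strichartz norms \cite{ST1}. In particular it controls $\sup_k2^{k/6}\|P_k\Psi\|_{L^6_tL^\infty_x}$, where $P_k$ are the Littlewood--Paley projections. By evenness and Proposition~\ref{p:mono}, $\Psi$ has $\la_+\approx\la_-\to0$ and $R\approx D\approx1$. Choose $2^k\approx1/\la(t)$. Then \eqref{dec} and Lemma~\ref{l:stab} give $\|P_k\Psi(s)\|_{L^\infty}\gtrsim1$ for $|s-t|\le1$. Letting $t\to\infty$ shows that the $S$-norm of $\Psi$ on $[0,\infty)$ is infinite.
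\end{proof}

\end{document}
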